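\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{oss}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\s}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\pv}{\mathrm{p.v.}\!}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\textbf{Stable nonlocal minimal hypersurfaces for $s$ close to $1$: the critical dimension is eight}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study stable critical points of the fractional $s$-perimeter for $s$ close to $1$. We prove that a stable cone in $\R^N$, smooth away from its vertex, is a half-space if $3\le N\le 7$, and that the Simons cone in $\R^8$ is stable. The critical dimension is therefore $8$, as had been conjectured; flatness was known for $N\le4$. We also obtain curvature bounds that are uniform as $s\to1$, and a separation of order $\sqrt{1-s}$ between sheets. These hold for $N\le6$, and for $N=7$ under an area bound.

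The obstacle is that oppositely oriented sheets may collapse, as $s\to1$, onto a hidden boundary. We keep the two orientations distinct and use variations that depend on the oriented normal. For the variation that opens one pair of adjacent sheets, the joint effect of all the other sheets has a sign. This reduces the problem to a stable supersolution of $\Delta u=1/u$.

Known reductions then give two consequences for $s$ close to $1$, up to dimension $7$. Stable solutions of the fractional Allen--Cahn equation are one-dimensional, and min-max nonlocal minimal hypersurfaces are smooth.
\end{abstract}

\section{Introduction}

Let $n\ge2$ and $s\in(0,1)$, and set $\s=1-s$ and $K(z)=|z|^{-(n+1+s)}$ for $z\in\R^{n+1}$. Let $\Om\subset\R^{n+1}$ be open. Let $E\subset\R^{n+1}$ be a measurable set such that $\Sigma=\p E\cap\Om$ is a smooth hypersurface, with $E$ lying on one side of it. Assume that
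\begin{equation}\label{eq:EL}
H_E(x):=\pv\int_{\R^{n+1}}(\chi_{E^c}-\chi_E)(y)\,K(y-x)\,dy=0\qquad\text{for all }x\in\Sigma .
\end{equation}
This is the Euler--Lagrange equation of the fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS}, and we say that $E$ is \emph{$s$-minimal} in $\Om$. It is \emph{stable} if the second variation is non-negative for deformations compactly supported in $\Om$ (see Section \ref{jacobi}). We write $\nu$ for the outer unit normal, $A$ for the second fundamental form, and $h=\dv_\Sigma\nu$ for the classical mean curvature.

The regularity theory of these objects is governed by the \emph{critical dimension} $N^*_s$. This is the least $N\ge3$ for which there is a cone in $\R^N$, other than a half-space, that is stable and $s$-minimal in $\R^N\setminus\{0\}$ and has non-empty smooth boundary there. Since $\s H_E$ tends to a multiple of $h$ as $s\to1$, Simons' theorem \cite{Sim} suggests the conjecture that $N^*_s=8$ for $s$ close to $1$ (see \cite{CFS}).

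For \emph{minimising} cones and $s$ close to $1$, flatness up to dimension $7$ is due to Caffarelli and Valdinoci \cite{CV}. For stable cones it was proved in $\R^3$ by Cabr\'e, Cinti and Serra \cite{CCS1}, and in $\R^4$ by Chan, Dipierro, Serra and Valdinoci \cite{CDSV}. The latter is the closest earlier work, and we know of no classification in dimensions $5$, $6$ or $7$.

\medskip

An example of D\'avila, del Pino and Wei \cite{DPW} shows why stability is harder to use than minimality. The cone $\{|x_{n+1}|<a|x'|\}$, where $x=(x',x_{n+1})$, is $s$-minimal for a suitable $a$ of order $\sqrt\s$. As $s\to1$ these sets disappear, while their boundaries converge to the hyperplane $P=\{x_{n+1}=0\}$ with multiplicity $2$. In other words, $P$ is a \emph{hidden boundary}. The limit is flat and stable, so no theorem on minimal cones can decide whether the approximating cones are stable.

\begin{thm}\label{thm:cones}
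There is $s_*\in(0,1)$ such that the following hold for every $s\in(s_*,1)$.
\begin{itemize}
\item[(i)] Let $2\le n\le6$ and let $E\subset\R^{n+1}$ be a cone with $\p E\setminus\{0\}$ smooth and non-empty. If $E$ is stable and $s$-minimal in $\R^{n+1}\setminus\{0\}$, then $E$ is a half-space.
\item[(ii)] The Simons cone $\{(y,z)\in\R^4\times\R^4:|y|<|z|\}$ is stable and $s$-minimal in $\R^8\setminus\{0\}$.
\end{itemize}
In particular $N^*_s=8$.
\end{thm}

\begin{oss}
No bound on the area, on the curvature or on the number of sheets is assumed in (i). Part (ii) is a short perturbation argument, included to determine $N_s^*$ exactly.
\end{oss}

Bellettini \cite{Bel} treats hidden boundaries for hypersurfaces with prescribed mean curvature. He lifts the hypersurfaces to the oriented Grassmannian bundle, with variables $(x,v)\in\R^{n+1}\times\Sp^n$, as oriented varifolds in the sense of \cite{Hut}. A hidden boundary then consists of two distinct pieces, $P_+$ and $P_-$. Vector fields that depend on $x$ alone detect only an average over these pieces. Fields that depend on $v$ move them independently, and a curvature bound makes such fields usable in the limit.

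A similar distinction appears here in both the first and the second variation. In the example, the field $\zeta(x')\mathbf e_{n+1}$ moves the two sheets together and detects only the stability of $P$. The field $\zeta(x')v$ pulls them apart. If the gap between the sheets is $2\sqrt\s\,u$, this field yields in the limit the equation and the quadratic form
\[
\Delta u=\frac1u,\qquad \int|\nabla\zeta|^2-\frac{\zeta^2}{u^2}.
\]
Here $u=|x'|/\sqrt{n-1}$. By the sharpness of Hardy's inequality, the form takes negative values exactly when $n\le6$.

Two difficulties arise in general. The first is that there may be arbitrarily many sheets. They all interact, with alternating signs, through the Toda-type system of \cite{DPW,CDSV}. We do not analyse that system. We apply $\zeta(x')v$ to \emph{one} pair of adjacent sheets, and find that the remaining sheets can only decrease both $\Delta u$ and the quadratic form (Proposition \ref{Prop:pair}). So $u$ is a stable supersolution of the scalar equation, and this is enough.

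The second difficulty is that no curvature bound is given. We obtain one by blowing up the curvature and the separation together. For $x\in\Sigma$ set
\begin{equation}\label{eq:Lambda}
d(x)=\inf\{|t|:t\ne0,\ x+t\nu(x)\in\Sigma\},\qquad \Lambda(x)=|A(x)|+\frac{\sqrt\s}{d(x)} .
\end{equation}
The function $\Lambda$ is locally bounded and scales like a curvature. Where it is bounded, each sheet satisfies a $C^{2,1/4}$ estimate that is uniform in $s$. The blow-up argument then also gives the following result, proved for $n=2$ in \cite{CDSV}.

\begin{thm}\label{thm:estimates}
Let $2\le n\le6$. There are $s_0\in(0,1)$ and $C>0$ such that, if $s\in(s_0,1)$ and $E$ is stable and $s$-minimal in $B_1\subset\R^{n+1}$, then
\[
|A|\le C,\qquad d\ge\frac{\sqrt{1-s}}{C},\qquad |h|\le C\sqrt{1-s}\qquad\text{on }\Sigma\cap B_{1/2}.
\]
For $n\le5$ the constants $s_0$ and $C$ depend only on $n$. For $n=6$ they depend also on an upper bound for $\Hc^6(\Sigma)$.
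\end{thm}

Theorem \ref{thm:cones} supplies the hypothesis of two known conditional results (see Section \ref{eight}).

\begin{cor}\label{cor}
Let $s\in(s_*,1)$ and $3\le N\le7$.
\begin{itemize}
\item[(a)] Every stable solution $u:\R^N\to(-1,1)$ of $(-\Delta)^{s/2}u=u-u^3$ depends on one Euclidean variable only.
\item[(b)] Every closed Riemannian manifold of dimension $N$ contains infinitely many smooth $s$-minimal hypersurfaces, in the sense of \cite{CFS}.
\end{itemize}
\end{cor}

\textit{\textbf{Relation to earlier work}}. The variations described above resemble those of \cite{Bel}, but our pointwise curvature bounds allow us to follow the oriented sheets one by one. The scale $\sqrt\s$ and the limiting interaction come from \cite{DPW,CDSV}. The plan of combining uniform Schauder estimates with a blow-up is that of \cite{CDSV}.

Reducing a stable system of layers to inequalities for a single gap has a precedent in the work of Wang and Wei \cite{WW} on the Allen--Cahn equation, where only neighbouring layers interact to leading order. The threshold $n\le6$ for stable solutions of $\Delta u=1/u$ is due to Meadows \cite{Mea}, and our test functions are of the type used by Farina \cite{Far}. For the classical Allen--Cahn equation, the classification of stable solutions in dimensions $4$ to $7$ is the subject of the recent works \cite{FS,LLW,OAI}, which we do not use.

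\medskip

\textit{\textbf{Other values of $s$}}. The number $s_*$ comes from a compactness argument and is not explicit. Some restriction on $s$ is expected, because the computations in \cite{DPW} indicate a stable non-flat cone in $\R^7$ for small $s$. In Theorem \ref{thm:estimates}, the area bound for $n=6$ serves only to apply a Bernstein theorem in $\R^7$.

\section{Preliminaries}

We write $B'_r$ for the ball of radius $r$ about the origin of $\R^n$, and $\om_n=|B'_1|$. From now on $s\ge3/4$.

\subsection{The Jacobi operator}\label{jacobi}

Let $\phi\in C^\infty_c(\Sigma)$ and $x\in\Sigma$. Choose $\eta\in C^\infty_c(\Om)$ equal to $1$ near $x$, and set
\begin{equation}\label{eq:J}
\begin{split}
J\phi(x)={}&\pv\int_\Sigma\big[\phi(y)-\phi(x)\,\eta(y)\,\nu(x)\cdot\nu(y)\big]K(y-x)\,d\Hc^n(y)\\
&-\phi(x)\int_E\nu(x)\cdot\nabla_y\big[(1-\eta(y))K(y-x)\big]\,dy .
\end{split}
\end{equation}
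By the divergence theorem this does not depend on $\eta$. If $E$ has locally finite perimeter in $\R^{n+1}$ with Euclidean growth, it reduces to
\[
J\phi(x)=\pv\int_{\p^*E}\big[\phi(y)-\phi(x)\,\nu(x)\cdot\nu(y)\big]K(y-x)\,d\Hc^n(y).
\]
The linearisation of $H_E$ along $\phi\nu$ is $-2J\phi$ (see \cite{DPW,FFMMM}, and \cite{CDSV} for the localised form). Stability means that
\begin{equation}\label{eq:stab}
\int_\Sigma\phi\,J\phi\,d\Hc^n\le0\qquad\text{for all }\phi\in C_c^\infty(\Sigma).
\end{equation}
Conditions \eqref{eq:EL} and \eqref{eq:stab} are preserved by rigid motions, by dilations, and by replacing $E$ with $E^c$.

\subsection{Sheets}\label{sheets}

Let $E$ be $s$-minimal in $\Om$ and let $p\in\Sigma$. Suppose that, for some $C_0\ge1$,
\begin{equation}\label{eq:H}
B_{1/C_0}(p)\subset\Om,\qquad \Lambda\le C_0\ \text{ on }\Sigma\cap B_{1/C_0}(p).
\end{equation}
Here and in Section \ref{classical}, the constants $c,C,\rho$ and those in $O(\cdot)$ depend on $n$ and $C_0$, but not on $s$. A small $\varepsilon=\varepsilon(n)>0$ will be fixed in the proof of Proposition \ref{Prop:schauder}.

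Choose coordinates with $p=0$ and $\nu(p)=\mathbf e_{n+1}$. By the curvature bound, $\Sigma$ contains a graph through $p$ over a ball of uniform size. After multiplication by a cutoff we obtain $\rho>0$ and $g\in C^\infty_c(\R^n)$ with
\[
g(0)=0,\qquad\nabla g(0)=0,\qquad|\nabla g|\le\varepsilon,\qquad\|g\|_{C^2}\le C,
\]
whose graph over $B'_{4\rho}$ lies in $\Sigma$. Let $\Gamma$ be the graph over $B'_\rho$, which we call the \emph{sheet} through $p$, and let $D=\{x_{n+1}<g(x')\}$. For $c$ small,
\begin{equation}\label{eq:sep}
\chi_E=\chi_D\ \text{ a.e. in }B_{c\sqrt\s}(x),\qquad\text{for every }x\in\p D\text{ with }|x'|<3\rho .
\end{equation}
Indeed, a point of such a ball is joined to its nearest point on $\p D$ by a normal segment shorter than $\sqrt\s/C_0$. By \eqref{eq:H}, this segment meets $\Sigma$ only at its foot.

The effect of the rest of $E$ on the sheet is measured by
\[
F(x)=\int(\chi_E-\chi_D)(y)\,K(y-x)\,dy,\qquad I(p)=-\int(\chi_E-\chi_D)(y)\,\nu(p)\cdot\nabla K(y-p)\,dy .
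\]
By \eqref{eq:sep}, at the points $x$ considered there we have
\begin{equation}\label{eq:F}
H_D(x)=2F(x),\qquad \s|F(x)|\le C\sqrt\s,\qquad \s|\nabla F(x)|\le C .
\end{equation}
These bounds use only $|\chi_E-\chi_D|\le1$, so the number of sheets plays no role.

\subsection{Results on minimal hypersurfaces}\label{known}

We use the following four results.
\begin{itemize}
\item[(B1)] A complete, connected, two-sided, stable minimal hypersurface immersed in $\R^m$, $m\le6$, is a hyperplane. See \cite{dCP,FCS,Pog} for $m=3$, \cite{CL} for $m=4$, \cite{CLMS} for $m=5$ and \cite{Maz} for $m=6$.
\item[(B2)] The same holds in $\R^7$ if the immersion is proper and its area in $B_R$ is $O(R^6)$ as $R\to\infty$. See \cite{Bel2}, and \cite{SS} for embeddings.
\item[(Si)] Let $n\le6$. A closed two-sided minimal hypersurface immersed in $\Sp^n$ whose cone is stable is totally geodesic \cite{Sim}.
\item[(Fr)] Suppose that a geodesic of length $\ell>0$ in $\Sp^n$, with endpoints $x$ and $y$, locally minimises the distance between two hypersurfaces. Then their mean curvatures satisfy $(n-1)\ell\le|h(x)|+|h(y)|$. This is Frankel's computation \cite{Fra}: one sums the second variation of length over a parallel orthonormal frame normal to the geodesic.
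\end{itemize}

\section{Nonlocal quantities and their classical counterpart}\label{classical}

We show that, under \eqref{eq:H}, the contribution of a sheet to its own equation is classical up to an error $O(\s)$. This is much smaller than the interaction between sheets, which can be of order $\sqrt\s$.

\begin{Prop}\label{Prop:schauder}
Under \eqref{eq:H} we have $\|g\|_{C^{2,1/4}(B'_\rho)}\le C$.
\end{Prop}

\begin{proof}
Let $G(t)=\int_0^t(1+\tau^2)^{-(n+1+s)/2}d\tau$. Integrating in the vertical variable gives
\begin{equation}\label{eq:graph}
H_D(x,g(x))=-2\,\pv\int_{\R^n}G\Big(\frac{g(x+z)-g(x)}{|z|}\Big)\frac{dz}{|z|^{n+s}},\qquad x\in\R^n .
\end{equation}
Put $\tau_zf(x)=f(x+z)+f(x-z)-2f(x)$ and $q_\pm=(g(x\pm z)-g(x))/|z|$. Since $G$ is odd,
\[
G(q_+)+G(q_-)=(q_++q_-)\,b(x,z),\qquad b(x,z)=\int_0^1G'\big(tq_+-(1-t)q_-\big)\,dt .
\]
We have $|b-1|\le C(n)\varepsilon^2$ and $|\nabla_xb|\le C$. Define
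\[
\Lc f(x)=\s\int_{\R^n}\tau_zf(x)\,b(x,z)\frac{dz}{|z|^{n+1+s}},
\]
and let $\Lc_0$ be the same operator with $b=1$. Then $\Lc g=-\s H_D$. By \eqref{eq:F}, the Lipschitz norm of $\Lc g$ on $B'_{3\rho}$ is at most $C$.

Let $\eta\in C_c^\infty(B'_{2\rho})$ equal $1$ on $B'_\rho$, and let $f=\eta g$. The function
\[
\tau_zf-\eta\,\tau_zg=g\,\tau_z\eta+\sum_\pm\big(\eta(\cdot\pm z)-\eta\big)\big(g(\cdot\pm z)-g\big)
\]
has $C^{0,1}(\R^n)$ norm at most $C\min\{|z|^2,1\}$. Since $\s\int\min\{|z|^2,1\}|z|^{-n-1-s}dz\le C(n)$, it follows that $\|\Lc f\|_{C^{0,1}(\R^n)}\le C$.

Set $\alpha=s-\frac12\in[\frac14,\frac12)$. The symbol of $\Lc_0$ is $-c_{n,s}|\xi|^{1+s}$, with $c_{n,s}$ bounded above and below for $s\in[\frac34,1)$. Hence the Littlewood--Paley pieces of $f$ satisfy $\|P_jf\|_\infty\le C(n)2^{-j(2+\alpha)}\|\Lc_0f\|_{C^{0,1/2}}$ for $j\ge1$. As $\alpha$ stays away from $0$ and $1$,
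\begin{equation}\label{eq:LP}
\|f\|_{C^{2,\alpha}}\le C(n)\big(\|\Lc_0f\|_{C^{0,1/2}}+\|f\|_\infty\big).
\end{equation}
For $|x-y|=r$ we have
\[
|\tau_zf(x)-\tau_zf(y)|\le C(n)[D^2f]_\alpha\min\{|z|^2r^\alpha,\ r|z|^{1+\alpha}\}.
\]
The integral of this minimum against $\s|z|^{-n-1-s}dz$ is at most $C(n)r^{1/2}$, as one sees by splitting at $|z|=r$. Moreover $\s\int|\tau_zf||z|^{-n-1-s}dz\le C$. With the bounds on $b$, this gives
\[
\|(\Lc-\Lc_0)f\|_{C^{0,1/2}}\le C(n)\varepsilon^2[D^2f]_\alpha+C .
\]
The seminorm $[D^2f]_\alpha$ is finite because $f$ is smooth. For $\varepsilon(n)$ small it can therefore be absorbed in \eqref{eq:LP}.
\end{proof}

\begin{Prop}\label{Prop:expansion}
Assume \eqref{eq:H}. Then
\begin{equation}\label{eq:h}
h(p)=\frac{2\s}{\om_n}F(p)+O(\s),\qquad\text{and in particular}\quad|h(p)|\le C\sqrt\s .
\end{equation}
If $\phi\in C_c^\infty(\Sigma)$, then
\begin{equation}\label{eq:Jexp}
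\frac{2\s}{\om_n}J\phi(p)=(\Delta_\Sigma\phi+|A|^2\phi)(p)+\frac{2\s}{\om_n}\Big(\int_{\Sigma\setminus\Gamma}\phi(y)K(y-p)\,d\Hc^n(y)+\phi(p)I(p)\Big)+O(\s),
\end{equation}
where the last error also depends on the $C^{2,1/4}(B_\rho')$ norm of $z\mapsto\phi(z,g(z))$. Finally, $I(p)\ge-C$.
\end{Prop}

\begin{proof}
For a symmetric matrix $Q$,
\begin{equation}\label{eq:moment}
\int_{B'_\rho}\frac{Qz\cdot z}{|z|^{n+1+s}}\,dz=\om_n\frac{\rho^\s}{\s}\operatorname{tr}Q=\Big(\frac{\om_n}\s+O(1)\Big)\operatorname{tr}Q,
\end{equation}
whereas $\int_{B'_\rho}|z|^{9/4-n-1-s}dz=O(1)$.

By Proposition \ref{Prop:schauder}, $|z|\,G(g(z)/|z|)=\frac12D^2g(0)z\cdot z+O(|z|^{9/4})$ in $B'_\rho$. Since $h(p)=-\Delta g(0)$, formulas \eqref{eq:graph} and \eqref{eq:moment} give $H_D(p)=\om_nh(p)/\s+O(1)$. Now \eqref{eq:h} follows from \eqref{eq:F}.

In \eqref{eq:J} take $\eta$ supported in $B_{c\sqrt\s}(p)$. Write $\chi_E=\chi_D+(\chi_E-\chi_D)$ and apply the divergence theorem in $D$. The integral over $\p D\setminus\Gamma$ is bounded, so
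\[
J\phi(p)=\pv\int_\Gamma\big[\phi(y)-\phi(p)\,\nu(p)\cdot\nu(y)\big]K(y-p)\,d\Hc^n+\int_{\Sigma\setminus\Gamma}\phi K(\cdot-p)\,d\Hc^n+\phi(p)I(p)+O(1).
\]
Regard $\phi$ on $\Gamma$ as a function of $z\in B'_\rho$. The first integrand, with respect to $dz$, equals
\begin{multline*}
\frac{\phi(z)\sqrt{1+|\nabla g(z)|^2}-\phi(0)}{(|z|^2+g(z)^2)^{(n+1+s)/2}}\\
=\frac{\nabla\phi(0)\cdot z+\frac12D^2\phi(0)z\cdot z+\frac12\phi(0)|D^2g(0)z|^2+O(|z|^{9/4})}{|z|^{n+1+s}} .
\end{multline*}
The linear term has principal value zero, and \eqref{eq:moment} yields \eqref{eq:Jexp}.

For the last assertion, note that $\chi_E-\chi_D$ is non-negative above $\p D$ and non-positive below it, while $-\p_{n+1}K(y)$ has the sign of $y_{n+1}$. So the integrand of $I(p)$ can be negative only between $\p D$ and $\{y_{n+1}=0\}$. In that region $|y_{n+1}|\le C\min\{|y'|^2,1\}$ and $|\p_{n+1}K|\le C|y_{n+1}||y'|^{-n-3-s}$, so its contribution is bounded.
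\end{proof}

We will consider sequences with the following property.
\begin{itemize}
\item[(S)] $s_k\to1$, and $E_k$ is stable and $s_k$-minimal in $\Om_k$, with boundary $\Sigma_k$. Each compact subset of a fixed open set $\Om$ lies in $\Om_k$ for large $k$, and on it the functions $\Lambda_k$ defined by \eqref{eq:Lambda} are bounded independently of $k$.
\end{itemize}
Take points $p_k\in\Sigma_k$ that converge in $\Om$. By \eqref{eq:h} and Proposition \ref{Prop:schauder}, the usual compactness theorem for pointed immersions gives a subsequence of $(\Sigma_k,p_k)$ converging to a connected minimal immersion $M$ in $\Om$. Precisely, each relatively compact domain of $M$ is embedded in $\Sigma_k$, for large $k$, as a normal graph that tends to zero in $C^2$. We call $M$ a \emph{leaf}. It is complete if $\Om=\R^{n+1}$. It is two-sided, because the outer normals converge.

\begin{lem}\label{lem:leaf}
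Under (S), every leaf is stable.
\end{lem}

\begin{proof}
Let $\phi\in C^\infty_c(M)$ be non-negative. Transplant it to $\phi_k\in C^\infty_c(\Sigma_k)$ by the normal graph, extending by zero. Locally $\phi_k$ is the restriction of a fixed smooth function, so the errors in \eqref{eq:Jexp} are uniform. Since $\phi_k\ge0$ and $I\ge-C$,
\[
\frac{2\s_k}{\om_n}J\phi_k\ge\Delta_{\Sigma_k}\phi_k+|A|^2\phi_k-C\s_k\qquad\text{on the support of }\phi_k .
\]
Then \eqref{eq:stab} gives $\int_M|A|^2\phi^2\le\int_M|\nabla\phi|^2$. For a general $\phi$, approximate $|\phi|$.
\end{proof}

\section{Hidden boundaries and the variation that opens them}

We now consider two adjacent sheets that collapse onto a hyperplane. They carry opposite orientations, and we deform them by the field $\zeta(x')v$, which on each sheet equals $\zeta\nu$.

\begin{Prop}\label{Prop:pair}
Assume (S), and let $U\subset\R^n$ be open and connected, with $U\times\{0\}\subset\Om$. Suppose that over every relatively compact subdomain of $U$, for large $k$, $\Sigma_k$ contains the graphs of two functions $g_k^-<g_k^+$ and has no point strictly between them. Suppose also that $g_k^\pm\to0$ in $C^2_{\rm loc}(U)$, and that
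\[
u_k=\frac{g_k^+-g_k^-}{2\sqrt{\s_k}}
\]
is bounded along some sequence of points in a compact subset of $U$.

Then a subsequence of $u_k$ converges locally uniformly to a positive function $u\in C^0(U)\cap W^{1,2}_{\rm loc}(U)$. For every non-negative $\zeta\in C^\infty_c(U)$,
\begin{equation}\label{eq:pair}
-\int\nabla u\cdot\nabla\zeta\le\int\frac\zeta u,\qquad\qquad\int\frac{\zeta^2}{u^2}\le\int|\nabla\zeta|^2 .
\end{equation}
\end{Prop}

\begin{proof}
Passing to complements if necessary, we assume that the region between the graphs lies in $E_k$. Write $p_k^\pm(x')=(x',g_k^\pm(x'))$. The outer normal at $p_k^\pm$ tends to $\pm\mathbf e_{n+1}$.

\medskip

\noindent\textit{Step 1: compactness.} We have $h(p_k^\pm)=\mp\dv\big(\nabla g_k^\pm/\sqrt{1+|\nabla g_k^\pm|^2}\big)$. Adding the two identities gives
\begin{equation}\label{eq:uk}
\dv(a_k\nabla u_k)=-\frac{h(p_k^+)+h(p_k^-)}{2\sqrt{\s_k}},
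\end{equation}
where the matrices $a_k$ tend to the identity locally uniformly. The right side is locally bounded by \eqref{eq:h}, and $u_k$ is locally bounded away from zero by \eqref{eq:sep}. By the Harnack inequality and the connectedness of $U$, $u_k$ is locally bounded above. The interior H\"older and energy estimates give a subsequence that converges to a positive $u$, locally uniformly and weakly in $W^{1,2}_{\rm loc}$.

\medskip

\noindent\textit{Step 2: the other sheets.} Let $x_k'\to x'\in U$. Write $p_k^\pm=p_k^\pm(x'_k)$ and $w_k=2\sqrt{\s_k}\,u_k(x'_k)$. Then $w_k$ is comparable to $\sqrt{\s_k}$, and so $w_k^{\s_k}\to1$.

Translate $p_k^+$ to the origin and dilate by $1/w_k$. On each fixed ball the curvature now tends to zero and, by \eqref{eq:sep}, distinct sheets stay a definite distance apart. Along a subsequence the boundaries converge to a locally finite family of disjoint hyperplanes. Two of them are $\{t=0\}$ and $\{t=-1\}$, where $t=x_{n+1}$, so all of them are horizontal. The dilated sets therefore converge in $L^1_{\rm loc}$ to
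\[
\R^n\times\big((-1,0)\cup T\big),
\]
for some $T\subset\R$ at positive distance from $[-1,0]$. The sets $D$ attached to $p_k^+$ and $p_k^-$ converge to $\{t<0\}$ and $\{t>-1\}$ respectively.

By \eqref{eq:sep}, the dilated integrands of $F$ and $I$ vanish on a fixed ball around the singularity of the kernel. We can thus pass to the limit by dominated convergence. Using $\int_{\R^n}(|z|^2+t^2)^{-(n+2)/2}dz=\om_nt^{-2}$, we find
\begin{align*}
\frac{w_kF(p_k^+)}{\om_n}&\to-1+\int_T\frac{dt}{t^2},&
\frac{w_k^2I(p_k^+)}{\om_n}&\to1+2\int_T\frac{dt}{t^3},\\
\frac{w_kF(p_k^-)}{\om_n}&\to-1+\int_T\frac{dt}{(t+1)^2},&
\frac{w_k^2I(p_k^-)}{\om_n}&\to1-2\int_T\frac{dt}{(t+1)^3}.
\end{align*}
The integrals in the right column have no sign individually. However,
\[
\frac1{t^3}-\frac1{(t+1)^3}>0\qquad\text{both for }t>0\text{ and for }t<-1 .
\]
Hence, whatever the set $T$,
\begin{equation}\label{eq:signs}
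\liminf_{k\to\infty}w_kF(p_k^\pm)\ge-\om_n,\qquad\liminf_{k\to\infty}w_k^2\big(I(p_k^+)+I(p_k^-)\big)\ge2\om_n .
\end{equation}
The points $x'_k$ and the subsequence were arbitrary, so these bounds hold locally uniformly in $U$.

\medskip

\noindent\textit{Step 3: first variation.} By \eqref{eq:h} and \eqref{eq:signs},
\[
-h(p_k^\pm)\le(2+o(1))\frac{\s_k}{w_k}+O(\s_k).
\]
Substituting in \eqref{eq:uk} gives $\dv(a_k\nabla u_k)\le1/u_k+o(1)$ locally uniformly. The first inequality in \eqref{eq:pair} follows.

\medskip

\noindent\textit{Step 4: second variation.} Let $\phi_k=\zeta(x')$ on the two graphs, and $\phi_k=0$ on the rest of $\Sigma_k$. At $p_k^\pm$, the integral over $\Sigma_k\setminus\Gamma$ in \eqref{eq:Jexp} includes the opposite graph. The dilation of Step 2 and Fatou's lemma show that this integral is at least $(\om_n\zeta-o(1))/w_k^2$.

Add \eqref{eq:Jexp} at the two points and use \eqref{eq:signs}. Uniformly on the support of $\zeta$,
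\[
\frac{2\s_k}{\om_n}\big(J\phi_k(p_k^+)+J\phi_k(p_k^-)\big)\ge2\Delta\zeta+\frac{8\s_k}{w_k^2}\zeta-o(1)=2\Big(\Delta\zeta+\frac\zeta{u_k^2}\Big)-o(1).
\]
Each of the two terms on the left is bounded below, by Proposition \ref{Prop:expansion}, and the area elements of both graphs tend to $1$. Multiplying by $\zeta$ and integrating, we deduce from \eqref{eq:stab} that $\int\zeta(\Delta\zeta+\zeta/u^2)\le0$. This is the second inequality in \eqref{eq:pair}.
\end{proof}

\begin{oss}
The cones of the introduction have $T=\emptyset$. For them both bounds in \eqref{eq:signs} are equalities, so the constants in \eqref{eq:pair} are the ones found in that example.
\end{oss}

\begin{lem}\label{lem:liouville}
Let $2\le n\le6$. No positive $u\in C^0(U)\cap W^{1,2}_{\rm loc}(U)$ satisfies \eqref{eq:pair} in either of the following cases:
\begin{itemize}
\item[(a)] $U=\R^n$;
\item[(b)] $U=\R^n\setminus\{0\}$ and $u$ is homogeneous of degree $1$.
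\end{itemize}
\end{lem}

\begin{proof}
By approximation, \eqref{eq:pair} holds for non-negative $\zeta\in W^{1,2}$ with compact support in $U$.

(a) Let $q=9/4$ and $f=u^{-q}$. For a Lipschitz function $\eta\ge0$ with compact support, set
\[
X=\int\eta^2|\nabla f|^2,\qquad Y=\int f^2|\nabla\eta|^2,\qquad Z=\int\eta^2u^{-2q-2}.
\]
Use $\zeta=\eta^2u^{-2q-1}$ in the first inequality of \eqref{eq:pair} and $\zeta=\eta f$ in the second. This gives
\[
\frac{2q+1}{q^2}X-\frac2q\sqrt{XY}\le Z\le\big(\sqrt X+\sqrt Y\big)^2 .
\]
Since $(2q+1)/q^2=88/81>1$, we obtain $X\le CY$ and then $Z\le CY$.

Take $\eta=\xi^{q+1}$, where $\xi\ge0$ equals $1$ on $B'_R$, vanishes outside $B'_{2R}$, and has $|\nabla\xi|\le2/R$. The inequality $Z\le CY$ becomes $\int(\xi/u)^{2q+2}\le C\int(\xi/u)^{2q}|\nabla\xi|^2$. By H\"older's inequality,
\[
\int_{B'_R}u^{-13/2}\le C\int|\nabla\xi|^{13/2}\le CR^{\,n-13/2}.
\]
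The right side tends to zero as $R\to\infty$, which is impossible.

(b) Let $r=|x'|$ and let $\zeta=\zeta(r)\ge0$ belong to $C_c^\infty(U)$. Use $\zeta^2/u$ in the first inequality of \eqref{eq:pair}. Since $\p_ru=u/r$,
\[
\int\frac{\zeta^2}{u^2}\ge\int\frac{\zeta^2|\nabla u|^2}{u^2}-2\int\frac{\zeta\zeta'}{r}\ge\int\frac{\zeta^2}{r^2}+(n-2)\int\frac{\zeta^2}{r^2}.
\]
The second inequality then gives $(n-1)\int\zeta^2/r^2\le\int|\nabla\zeta|^2$. The best constant in Hardy's inequality for such $\zeta$ is $(n-2)^2/4$, which is less than $n-1$ when $2\le n\le6$.
\end{proof}

\section{Proof of Theorems \ref{thm:cones}(i) and \ref{thm:estimates}}

Both proofs use the following consequence of the previous section.

\begin{lem}\label{lem:blowup}
Let $2\le n\le6$. Assume (S) with $\Om=\R^{n+1}$ and $0\in\Sigma_k$. If every leaf is flat, then $\Lambda_k(0)\to0$.
\end{lem}

\begin{proof}
Leaves are $C^2$ limits, so $|A|\to0$ locally uniformly. If the conclusion fails, then $d(0)\le C\sqrt{\s_k}$ along a subsequence. Rotate so that the normal line at $0$ is vertical, and let $q_k\ne0$ be a point of $\Sigma_k$ on this line with $|q_k|=d(0)$.

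Through $0$ and $q_k$ there pass two disjoint, almost flat discs contained in $\Sigma_k$, with radii tending to infinity. They converge to hyperplanes through the origin. These hyperplanes cannot cross, so both are horizontal. The discs therefore give graphs $g_k^-<g_k^+$ that tend to zero in $C^2_{\rm loc}(\R^n)$.

Suppose that a point of $\Sigma_k$ lies strictly between the graphs, over a fixed ball. For large $k$ it lies on a third such graph, trapped between the first two. That graph meets the open segment from $0$ to $q_k$, against the definition of $d(0)$.

Proposition \ref{Prop:pair} thus applies with $U=\R^n$, and contradicts Lemma \ref{lem:liouville}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimates}]
It suffices to bound $\Lambda$ on $\Sigma\cap B_{9/16}$, since the estimate for $h$ then follows from \eqref{eq:h}. Suppose that there is no such bound along a sequence $E_k$ with $s_k\to1$. When $n=6$, the areas $\Hc^n(\Sigma_k)$ are also bounded.

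Choose $x_k\in\Sigma_k\cap B_{5/8}$ at which $(\frac58-|x|)\Lambda_k(x)$ is at least half of its supremum. Translate $x_k$ to the origin and dilate by $\Lambda_k(x_k)$. The new sequence has $\Lambda_k(0)=1$, and $\Lambda_k\le4$ on balls whose radii tend to infinity. So (S) holds with $\Om=\R^{n+1}$. If $n\le5$, all leaves are flat by Lemma \ref{lem:leaf} and (B1). This contradicts Lemma \ref{lem:blowup}.

\medskip

For $n=6$ we check the hypothesis of (B2). Let $W(x,y)$, $y>0$, be the extension \cite{CS} of $f=\chi_E-\chi_{E^c}$. It is the convolution of $f$ with the probability kernel proportional to $y^s(|x|^2+y^2)^{-(n+1+s)/2}$. The scale-invariant quantity
\[
\Phi(x_0,r)=r^{s-n-1}\int_{\{|x-x_0|^2+y^2<r^2,\ y>0\}}y^{1-s}|\nabla W|^2\,dx\,dy
\]
is non-decreasing in $r$, as long as $E$ is $s$-minimal in a neighbourhood of $\overline{B_r(x_0)}$. This is the monotonicity formula of \cite{CRS}, proved for stationary sets in \cite{MSW}.

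We first bound $\Phi$ from above, before dilating. Let $\eta\in C_c^\infty(B_1)$ equal $1$ on $B_{3/4}$, with $0\le\eta\le1$. The weighted energy of the extension of $\eta f$ is a bounded multiple of
\[
\iint|\eta f(x)-\eta f(\tilde x)|^2K(x-\tilde x)\,dx\,d\tilde x\le C\|\eta f\|_{BV}\int\min\{|z|,1\}K(z)\,dz\le\frac{C\,(1+\Hc^n(\Sigma_k))}{\s_k}.
\]
The extension of $(1-\eta)f$ has gradient at most $Cy^{s-1}$ on $B_{11/16}\times(0,1)$. Hence $\s_k\Phi(x_k,\frac1{16})\le C$. After the dilation, monotonicity gives $\s_k\Phi(0,2R)\le C$ for every fixed $R\ge1$ and all large $k$, with $C$ independent of $R$.

We now bound $\Phi$ from below, after dilating. Let $x\in\Sigma_k\cap B_R$ and $0<y<\s_k$. By \eqref{eq:sep}, at scale $y$ around $x$ the set $E_k$ converges to a half-space, uniformly in $x$ and $y$. So $W(x-y\nu,y)-W(x+y\nu,y)\ge c$, and
\[
\int_{-y}^y|\nabla W(x+t\nu(x),y)|^2\,dt\ge\frac cy .
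\]
These normal segments are disjoint, again by \eqref{eq:sep}, and the normal coordinates have Jacobian close to $1$. Therefore
\[
(2R)^{n+\s_k}\,\s_k\Phi(0,2R)\ge c\,\Hc^n(\Sigma_k\cap B_R)\,\s_k\int_0^{\s_k}y^{-s_k}dy=c\,\s_k^{\s_k}\,\Hc^n(\Sigma_k\cap B_R).
\]
It follows that every leaf has area at most $CR^n$ in $B_R$. Having bounded curvature, it is also proper. By Lemma \ref{lem:leaf} and (B2) it is flat, and Lemma \ref{lem:blowup} again gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cones}(i)]
Fix $n$. Suppose that $s_k\to1$ and that $E_k$ are cones as in the statement, none of them a half-space. Let $L_k=\Sigma_k\cap\Sp^n$, a closed embedded hypersurface of $\Sp^n$. We pass to subsequences without relabelling.

\medskip

\noindent\textit{Step 1: $\sup_{L_k}\Lambda_k$ is bounded.} Otherwise choose $x_k\in L_k$ at which $\Lambda_k$ is at least half of its supremum, with $x_k\to e$. Translate $x_k$ to the origin and dilate by $\Lambda_k(x_k)$. Since $\Lambda_k$ is homogeneous of degree $-1$, the new sequence satisfies (S) with $\Om=\R^{n+1}$ and has $\Lambda_k(0)=1$.

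The radial direction is tangent to a cone, so $e$ is tangent to every leaf at every point. Each leaf is thus a product $M'\times\R e$, with $M'$ a complete two-sided minimal hypersurface in $\R^n$. By Lemma \ref{lem:leaf} the product is stable, and testing with product functions shows that $M'$ is stable. Since $n\le6$, (B1) implies that $M'$ is flat (this is trivial if $n=2$). This contradicts Lemma \ref{lem:blowup}.

So the original sequence satisfies (S) with $\Om=\R^{n+1}\setminus\{0\}$. In particular, $L_k$ has bounded curvature in $\Sp^n$, and its mean curvature satisfies $|h|\le C\sqrt{\s_k}$.

\medskip

\noindent\textit{Step 2: the area of $L_k$ is bounded.} Since $L_k$ is embedded and has bounded curvature, there is $r>0$, independent of $k$, with the following property. For $p\in L_k$, the part of $L_k$ in the geodesic ball $B_r(p)$ lies on finitely many disjoint graphs of small slope over a disc of radius $20r$, in normal coordinates at $p$. These graphs are ordered by height. Two points of $L_k\cap B_r(p)$ are at intrinsic distance less than $3r$ if they lie on the same graph, and more than $10r$ otherwise. In the second case their distance in $\Sp^n$ is at least $c\sqrt{\s_k}$, by \eqref{eq:sep}.

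Call a geodesic segment an \emph{$m$-segment} if it contains $m+1$ points of $L_k$ whose mutual intrinsic distances are at least $5r$. Fix $m\ge1$ and suppose that the areas tend to infinity. For large $k$, some ball $B_{r/4}(p)$ meets more than $m$ graphs. A segment in this ball that joins the lowest of them to the highest crosses all the others, so it is an $m$-segment.

By compactness there is a shortest $m$-segment $\gamma$. Its length satisfies
\[
c\,m\sqrt{\s_k}\le\ell\le r/2 .
\]
Let $p\in L_k$ be an endpoint of $\gamma$, and consider the lowest and the highest graph that $\gamma$ meets. Every segment in $B_r(p)$ that joins these two graphs is an $m$-segment. By minimality, $\gamma$ joins them and locally minimises the distance between them. Then (Fr) gives $\ell\le C\sqrt{\s_k}$. Hence $m\le C/c$, which is false for large $m$.

\medskip

\noindent\textit{Step 3: the cones are graphs.} By Steps 1 and 2, every pointed limit of the $L_k$ is a closed two-sided minimal hypersurface of $\Sp^n$. Its cone is a leaf, so it is stable by Lemma \ref{lem:leaf}, and the limit is an equator by (Si).

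Distinct equators cross transversally and $L_k$ is embedded, so only one equator occurs along our subsequence. We may take it to be $\{x_{n+1}=0\}$. The projection of $L_k$ onto it is a finite covering, whose sheets can be ordered by height. Thus $\Sigma_k$ is the union of the graphs of functions
\[
g_k^1<\dots<g_k^m\qquad\text{on }\R^n\setminus\{0\},
\]
which are homogeneous of degree $1$ and tend to zero in $C^2_{\rm loc}$. By Step 2 we may assume that $m$ does not depend on $k$.

\medskip

\noindent\textit{Step 4: $m=1$.} Suppose that $m\ge2$. By (Fr), the components of $L_k$ given by $g_k^1$ and $g_k^2$ are at distance at most $C\sqrt{\s_k}$. So $g_k^2-g_k^1\le C\sqrt{\s_k}$ at some point of $\Sp^{n-1}$. Proposition \ref{Prop:pair} applies on $U=\R^n\setminus\{0\}$ and gives a function $u$ that is homogeneous of degree $1$. This contradicts Lemma \ref{lem:liouville}(b).

\medskip

\noindent\textit{Step 5: conclusion.} Now $E_k$ or its complement is the subgraph of a Lipschitz function $g$, smooth away from the origin and homogeneous of degree $1$. Formula \eqref{eq:graph} holds for this $g$, and its left side vanishes for $x\ne0$. Differentiating it gives
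\[
\pv\int_{\R^n}G'\Big(\frac{g(x+z)-g(x)}{|z|}\Big)\frac{\p_ig(x+z)-\p_ig(x)}{|z|^{n+1+s_k}}\,dz=0\qquad(x\ne0).
\]
The function $\p_ig$ is homogeneous of degree $0$, so it attains its maximum at some $x\ne0$. At that point the integrand is non-positive, and $G'>0$, so $\p_ig$ is constant. This holds for every $i$. Hence $E_k$ is a half-space, a contradiction.
\end{proof}

\section{Dimension eight and consequences}\label{eight}

\begin{proof}[Proof of Theorem \ref{thm:cones}(ii)]
Let $E$ be the Simons cone, so that $n=7$ and $|A|^2=6/|x|^2$. Each point of $\Sigma$ is fixed by a linear isometry that exchanges $E$ with its complement. Therefore $H_E=0$ for every $s$.

Let $\psi(x)=|x|^{-5/2}$. The integral defining $J\psi$ converges at the vertex and at infinity, uniformly for $s\ge3/4$. By symmetry and scaling, $J\psi=\lambda_s|x|^{-7/2-s}$ for a constant $\lambda_s$. Apply the Taylor expansion from the proof of \eqref{eq:Jexp} to a fixed neighbourhood of a point with $|x|=1$. The rest of $\Sigma$ contributes $O(1)$, so
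\[
\frac{2\s}{\om_7}\lambda_s=\Delta_\Sigma\psi+|A|^2\psi+O(\s)=-\frac{25}4+6+O(\s).
\]
Thus $J\psi<0$ for $s$ close to $1$. Given $\phi\in C_c^\infty(\Sigma)$, write $\phi=\eta\psi$. Then
\[
\int_\Sigma\phi\,J\phi=\int_\Sigma\eta^2\psi\,J\psi-\frac12\int_\Sigma\int_\Sigma\psi(x)\psi(y)\big(\eta(x)-\eta(y)\big)^2K(x-y)\le0,
\]
which is \eqref{eq:stab}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm:cones}(i), in each dimension from $3$ to $7$ the only stable $s$-minimal cones that are smooth away from the vertex are half-spaces. (A solution of \eqref{eq:EL} with $C^2$ boundary is smooth, by the bootstrap in \cite{BFV}.)

Cabr\'e, Cinti and Serra \cite{CCS2} prove that this classification, up to dimension $N$, forces every stable solution of $(-\Delta)^{s/2}u=u-u^3$ in $\R^N$ with $|u|<1$ to be one-dimensional. This gives (a).

Caselli, Florit-Simon and Serra \cite{CFS} construct infinitely many $s$-minimal hypersurfaces in every closed Riemannian manifold. They prove that these are smooth when the dimension of the manifold is less than $N^*_s$. This gives (b).
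\end{proof}

\end{document}
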